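\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,parskip}
\usepackage[T1]{fontenc}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem*{qsnonum}{Question}

\newcommand{\Qed}{\hfill \qedsymbol \medskip}
\def\ZZ{\mathbb{Z}}
\def\RR{\mathbb{R}}
\def\cA{\mathcal{A}}
\def\cC{\mathcal{C}}
\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Rot}{Rot}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\w}{wind}

\begin{document}

\title{Uniqueness of action selectors on closed surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix an area form on a closed surface. An action selector assigns to each Hamiltonian, continuously, the action of one of its $1$-periodic orbits. Humili\`ere, Le Roux and Seyfaddini raised the question of how far such invariants are determined by their formal properties, and treated autonomous Hamiltonians on aspherical surfaces.
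We prove that every closed surface, including the sphere, has exactly one action selector carried by orbits of Conley--Zehnder index one. Consequently the Oh--Schwarz invariant of the fundamental class does not depend on the coefficients. On the sphere, this invariant and the Entov--Polterovich quasimorphism are computed by braids of periodic orbits. The proof replaces a Hamiltonian by a weighted braid and unwinds the braid by a flow of its weights.
\end{abstract}

\maketitle

\section{Introduction}

\emph{Are spectral invariants determined by their formal properties?}
This question was raised by Humili\`ere, Le Roux and Seyfaddini in~\cite{HLS}. They show that on the plane and on closed surfaces of positive genus a short list of axioms determines the spectral invariant of every \emph{autonomous} Hamiltonian, and they propose to look for uniqueness beyond that setting.

Spectral invariants can be constructed in several ways and over several rings, and a general uniqueness theorem compares all these constructions at once. We prove such a theorem for all Hamiltonians on all closed surfaces. The only axioms are continuity and spectrality in the correct degree.

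\medskip

Let $(\Sigma,\omega)$ be a closed connected surface with an area form. A function $H \in C^\infty(S^1\times\Sigma)$ generates an isotopy by the rule $\omega(X_H,\cdot)=-dH$. A \emph{capped fixed point} $\hat x$ is a fixed point of the time-one map with contractible trajectory, together with a homotopy class of disks $D$ bounded by this trajectory. Its action is
\[
 \cA_H(\hat x)=\int_0^1 H_t(x(t))\,dt-\int_D\omega .
\]
We call $H$ non-degenerate if its contractible fixed points are non-degenerate. The Conley--Zehnder index is normalized so that a critical point of a $C^2$-small function with Morse index $i$ has index $i-1$.

An \emph{action selector of degree $d$} is a $C^\infty$-continuous function $s\colon C^\infty(S^1\times\Sigma)\to\RR$ such that, for every non-degenerate $H$, the number $s(H)$ is the action of a capped fixed point of index $d$. The basic example, of degree $1$, is the spectral invariant $c$ of the fundamental class, defined by Schwarz~\cite{Sc} and Oh~\cite{Oh}. For definiteness we take it with coefficients in $\ZZ_2$.

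\begin{qsnonum}
Is every action selector of degree $1$ equal to $c$?
\end{qsnonum}

The answer is positive in every genus.

\begin{thm}\label{T:main}
On every closed surface, $c$ is the only action selector of degree $1$.
\end{thm}

The construction of $c$ gives a selector of degree $1$ over $\ZZ$ and over every field. Hence:

\begin{cor}\label{C:coeff}
On a closed surface, the spectral invariants of the fundamental class over $\ZZ$ and over all fields coincide. So do the associated spectral norms.
\end{cor}

We spell out a second consequence for the sphere, to which the uniqueness theorem of~\cite{HLS} does not apply even for autonomous Hamiltonians. A set of capped orbits with distinct underlying orbits is \emph{positive} if the capping disks can be chosen so that their graphs in $D^2\times\Sigma$ meet transversally and positively. Let $mp(H)$ be the family of sets which are maximal among positive sets of capped orbits of index $1$. Connery-Grigg~\cite{CG} constructs a Hofer-continuous invariant $c_{im}$ and proves that, for non-degenerate $H$, it equals the right-hand side of \eqref{E:minimax} below. In particular, $c_{im}$ is a selector of degree $1$.

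\begin{cor}\label{C:sphere}
For every non-degenerate Hamiltonian $H$ on $S^2$,
\begin{equation}\label{E:minimax}
 c(H)=\min_{X\in mp(H)}\ \max_{\hat x\in X}\ \cA_H(\hat x).
\end{equation}
If $H$ has mean zero and all its iterates $H^{\#n}$ are non-degenerate, then the Entov--Polterovich quasimorphism~\cite{EP} of its time-one map, normalized as $\lim c(H^{\#n})/n$, equals
\[
 \lim_{n\to\infty}\ \frac1n\ \min_{X\in mp(H^{\#n})}\ \max_{\hat x\in X}\ \cA_{H^{\#n}}(\hat x).
\]
\end{cor}

In Section~\ref{S:Braids} we express the action by winding numbers and replace a Hamiltonian by a braid with weighted strands. Section~\ref{S:Stab} shows that the difference of two selectors is an invariant of this braid. In Section~\ref{S:Models} we put the braid in Nielsen--Thurston form and find a variation of the weights under which all orbits of a given odd index change their action at the same speed. Section~\ref{S:Proof} follows this variation until the braid disappears, which proves Theorem~\ref{T:main} for $S^2$. Section~\ref{S:Surf} removes an obstruction, coming from flux, which appears in positive genus.

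\medskip

Related results: one motivation is Khanevsky's paper~\cite{Kh}. It observes that orbits of an autonomous flow are partially ordered by nesting, which restricts their winding numbers. Combined with the braid stability of Alves and Meiwes~\cite{AM}, this shows that even integrable maps need not be Hofer limits of autonomous ones. In particular, Theorem~\ref{T:main} cannot be deduced from the autonomous case by continuity. As in~\cite{Kh}, we pass from a Hamiltonian to a braid and then compute with winding numbers. Here the non-autonomous part of the braid has to be dismantled, instead of serving as an obstruction.

The closest earlier results are those of \cite{HLS} and \cite{CG}. The latter shows that $c_{im}=c$ for autonomous Hamiltonians on aspherical surfaces and leaves the general comparison open; see~\cite{AMS} for a recent use of $c_{im}$. The axioms of~\cite{HLS} include non-triviality and a max formula in place of our condition on the index. We do not decide whether those axioms imply the index condition. In higher dimensions uniqueness fails: Kawamoto and Shelukhin~\cite{KS} show that spectral invariants of higher-dimensional complex projective spaces depend on the coefficients.

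Following a selector along a deformation with known spectrum is a standard technique, used throughout~\cite{HLS}. Our smooth normal forms are a variant of those of Cotton-Clay~\cite{CC}, who also uses the invariant foliations to control indices. The new ingredient is the flow of weights.

\section{Braids and the action}\label{S:Braids}

By a \emph{map} we mean an element $f$ of the universal cover of $\Diff_0(\Sigma)$, that is, an isotopy $f_t$ up to homotopy with fixed ends. The same letter denotes its time-one map. Trajectories are drawn in $Y=S^1\times\Sigma$, oriented by $dt\wedge\omega$. This identifies $Y$ with the mapping torus of $f$, and periodic orbits with closed braids.

An $f$-invariant $2$-form $\mu$ defines a real $1$-cycle $Z_\mu$, the $\mu$-integral of the arcs $\{(t,f_t(z))\}_{t\in[0,1]}$. For a compact surface $C$ mapped to $Y$ we have $Z_\mu\cdot C=\int n_C\,d\mu$, where $n_C(z)$ is the intersection number of the arc of $z$ with $C$. The function $n_C$ is defined almost everywhere and is integrable by the area formula.

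The projection of $Z_\mu$ represents the rotation vector $\Rot(f,\mu)\in H_1(\Sigma;\RR)$. We call $(f,\mu)$ a \emph{Hamiltonian pair} if $\mu$ is an area form and $\Rot(f,\mu)=0$. By the theorems of Moser and Banyaga (see~\cite{MS}), $f$ is then represented by a $\mu$-Hamiltonian isotopy, unique up to homotopy.

Let $\hat x,\hat y$ be capped fixed points, with closed orbits $\Gamma_x,\Gamma_y\subset Y$. The two cappings and a path between their centers form a homotopy between the two trajectories. Its graph is a cylinder $C$ with $\partial C=\Gamma_x-\Gamma_y$. Whenever $\Rot(f,\mu)=0$, the number
\[
 \Delta_\mu(\hat x,\hat y)=-Z_\mu\cdot C
\]
does not depend on the path. It is linear in $\mu$. For a Hamiltonian pair generated by $H$,
\begin{equation}\label{E:action}
 \Delta_\mu(\hat x,\hat y)=-\int_C(\mu-dH\wedge dt)=\cA_H(\hat x)-\cA_H(\hat y).
\end{equation}
In the plane $\Gamma_z\cdot C=\w(x,z)-\w(y,z)$, so this is the familiar description of the action as an averaged winding number.

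\begin{dfn}
A \emph{weighted braid} $(f,B,m)$ consists of a map $f$, a finite union $B$ of disjoint closed disks permuted by $f$, and $f$-invariant masses $m\geq0$ of these disks, not all zero. The first return map must be the identity near each disk. The disks come with an invariant family of non-negative $2$-forms of mass one, supported in their interiors. We denote by $\mu_m$ the combination of these forms with coefficients $m$, and require that $\Rot(f,\mu_m)=0$.
\end{dfn}

We abbreviate $\Delta_{\mu_m}$ to $\Delta_m$. The next lemma shows that finitely many strands suffice to record all the action differences.

\begin{lem}\label{L:closing}
Let $(\phi,\omega)$ be a Hamiltonian pair with finitely many fixed points. There is a Hamiltonian isotopy $\psi_u$, $u\in[0,1]$, supported away from $\Fix(\phi)$, such that all the maps $\psi_u\phi$ have the same fixed points and the same function $\Delta_\omega$. Moreover, there is a weighted braid $(\psi_1\phi,B,m)$ with $\Delta_m=\Delta_\omega$.
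\end{lem}
Proof:
Consider the following finitely many surfaces in $Y$: the fiber $\{1/2\}\times\Sigma$, the vertical tori over a basis of $H_1(\Sigma)$, and one cylinder $C$ for each pair of contractible fixed points. (A change of cappings adds to $C$ a multiple of the fiber.) Let $n(z)\in\ZZ^r$ list their intersection numbers with the arc of $z$. These surfaces meet $\{0\}\times\Sigma$ in a closed null set. Choose disjoint open disks $Q_1,Q_2,\ldots$ which avoid this set, satisfy $\phi(Q_j)\cap Q_j=\emptyset$, and cover almost all of $\Sigma$.

Let $Q_j'\subset Q_j$ consist of the points whose full orbit misses $Q_1,\ldots,Q_{j-1}$. For $z\in Q_j'$ let $N(z)$ be the Birkhoff sum of $n$ up to the first return to $Q_j$. Kac's formula gives
\[
 \int_\Sigma n\,d\omega=\sum_j\int_{Q_j'}N\,d\omega .
\]
The barycenter of a probability measure on $\RR^r$ lies in the convex hull of every set of full measure. So the right-hand side is a finite sum $\sum m_iN(z_i)$ with $m_i>0$, where each value $N(z_i)$ is attained on a set of positive measure. We may therefore take the $z_i$ generic and on distinct orbits. Let $p_i$ be their return times.

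Choose $\psi_u$, compactly supported in the disks $Q_j$ which contain some $z_i$, so that $\psi_1=\phi^{-p_i}$ near $\phi^{p_i}(z_i)$ and $\psi_1$ is the identity near $\phi^l(z_i)$ for $0<l<p_i$. Since $\phi$ displaces each $Q_j$, no fixed points are created. Now $(\psi_1\phi)^{p_i}$ is the identity near $z_i$. Let $B$ consist of small disks along these periodic orbits, with masses $m_i$.

The arcs added to the trajectories stay in the disks $Q_j$, so they miss our surfaces. Thus the intersection numbers of $Z_\omega$ with these surfaces do not depend on $u$, and they agree with those of $Z_{\mu_m}$. This gives $\Rot(\psi_1\phi,\mu_m)=0$ and $\Delta_m=\Delta_\omega$.
\Qed

\section{Selectors and stability of braids}\label{S:Stab}

We use three standard facts \cite{Sc,Oh}.
\begin{itemize}
\item The action spectrum of every $H$ has measure zero.
\item $c$ is a selector of degree $1$, and $c^-(H)=-c(\bar H)$, where $\bar H_t=-H_{-t}$, is a selector of degree $-1$.
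\item $c\geq c^-$.
\end{itemize}

From now on $s,s'$ are selectors of degrees $d,d'\in\{1,-1\}$, and
\[
 G=s-s'.
\]
By approximation, a selector takes values in the spectrum also when $H$ is degenerate. Suppose a continuous family of Hamiltonians generates conjugates of one map. By \eqref{E:action}, their spectra agree up to a continuous shift. Both selectors follow this shift, so $G$ is constant on the family.

Consequently $G$ extends to Hamiltonian pairs. Choose $h\in\Diff_0(\Sigma)$ with $h^*\mu=a\omega$ for a constant $a$, and put $G(f,\mu)=aG(H)$, where $H$ generates $h^{-1}fh$. By Moser's theorem the possible choices of $h$ form a connected set. The extension is homogeneous of degree one in $\mu$ and continuous along smooth families. Its value is always of the form $\Delta_\mu(\hat x,\hat y)$.

A \emph{realization} of a weighted braid $(f,B,m)$ is a Hamiltonian pair $(g,\nu)$ such that $g$ is isotopic to $f$ relative to a neighborhood of $B$. All the weighted braids used below have realizations.

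\begin{prop}\label{P:stab}
The limit
\[
 G(f,B,m)=\lim_{\epsilon\to0^+}G(g,\mu_m+\epsilon\nu)
\]
exists and does not depend on the realization $(g,\nu)$. It is continuous and homogeneous in $m$.
\end{prop}
Proof:
First we join two realizations by a smooth path of realizations $(g_u,\nu_u)$. Interpolate the forms linearly, and take any isotopy $g_u$ relative to a neighborhood of $B$. The forms $g_u^*\nu_u$ and $\nu_u$ agree near $B$ and have equal integrals over the connected surface $\Sigma\setminus B$. So Moser's argument, applied away from $B$, makes $g_u$ preserve $\nu_u$. Every class in $H^1(\Sigma;\RR)$ has a representative vanishing near $B$. Composing with the flows of the dual vector fields, we achieve $\Rot(g_u,\nu_u)=0$. Both corrections are trivial at $u=0,1$.

Normalize the total mass of $m$ to be $1$, and let $a=1+O(\epsilon)$ be the area of $\mu_m+\epsilon\nu_u$. For some capped fixed points of $g_u$,
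\[
 G(g_u,\mu_m+\epsilon\nu_u)=\Delta_m(\hat x,\hat y)+\epsilon\Delta_{\nu_u}(\hat x,\hat y).
\]
A change of cappings changes the right-hand side by an integer multiple of $a$. By compactness, we can choose for all $u,x,y$ cappings and cylinders $C$ with uniformly bounded derivatives. For these choices the second term is $O(\epsilon)$. The first is $-\sum m_in_i$, where the bounded integers $n_i$ are the intersection numbers of $C$ with the closed strands of $B$.

Hence $G/a$ lies within $K\epsilon$ of a set $F_m+\ZZ$ with $\#F_m\leq N$, where $K$ and $N$ do not depend on $u$ and $m$. For small $\epsilon_0$, the components of the $K\epsilon_0$-neighborhood of this set have length at most $2NK\epsilon_0$. By continuity, the same bound holds for the oscillation of $G/a$ on $(u,\epsilon)\in[0,1]\times(0,\epsilon_0]$. So the limit exists, is independent of $u$, and is uniform in the normalized $m$.
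\Qed

In particular, $G(f,B,m)$ is unchanged by isotopies supported away from $B$, and by adding or forgetting disks of mass zero.

\section{Normal forms and the index}\label{S:Models}

\subsection{Models}
All polar coordinates $(r,\theta)$ below have $\theta\in\RR/\ZZ$, with $dr\wedge d\theta$ positive.

We first recall how to smooth a pseudo-Anosov map, compare~\cite{CC}. Start with a closed surface with a finite invariant set of marked points which contains all the singularities. One-pronged singularities are allowed. Near a marked point with $k$ prongs the invariant area form is $dr\wedge d\theta$. The map is the time-one map of the Hamiltonian $\kappa r\sin(2\pi k\theta)$, $\kappa>0$, followed by a rotation through some $j/k$.

Replace $\kappa r$, for small $r$, by a function $b(r)$ which vanishes for $r\leq r_0$, satisfies $b'>0$ for $r>r_0$, and satisfies $b''>0$ just to the right of $r_0$. Then remove the disk $r<r_0$. This creates no fixed points with $r>r_0$. Indeed, the new flow preserves each ray on which the sine vanishes and each sector between such rays, and a non-trivial rotation moves all of them. If the rotation is trivial, note that $r$ is strictly monotone along orbits in the rays and $\theta$ is strictly monotone along orbits in the sectors.

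\begin{dfn}\label{D:model}
A \emph{model} is a map $f$ with an invariant decomposition of $\Sigma$, along finitely many disjoint circles, into connected subsurfaces of three kinds.
\begin{itemize}
\item \emph{Periodic pieces}, on which some power of $f$ is the identity. Either $f$ itself is the identity (an \emph{identity piece}), or $f$ has no fixed point in the piece.
\item \emph{Twist annuli}, on which the first return map is $(r,\theta)\mapsto(r,\theta+a(r))$, $r\in[0,1]$. Here $a$ is strictly monotone, and $a'$ vanishes to infinite order at the ends. We require that $f$ have no fixed point in the interior. Thus the \emph{twist} $\tau=a(1)-a(0)$ of an invariant twist annulus satisfies $0<|\tau|\leq1$.
\item \emph{Pseudo-Anosov pieces}, smoothed as above.
\end{itemize}
Each circle of the decomposition has a periodic piece on exactly one side. In addition, each periodic piece $R$ has a mass $m_R\geq0$. The masses are $f$-invariant, not all zero, and satisfy $\sum m_Rv_R=0$, where $v_R\in H_1(\Sigma;\RR)$ is the rotation vector of the points of $R$.
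\end{dfn}

The map of a model preserves an area form, obtained by gluing. Placing the masses in cycles of small disks inside the periodic pieces, we get a weighted braid. We write $G(f,m)$ for its invariant.

A boundary circle of a periodic piece $R$ is a \emph{twist end} or a \emph{prong end}, according to what lies on its other side. The periodic piece across a twist annulus is a \emph{neighbor} of $R$. We let $k_R$ be the total number of prongs at the prong ends of $R$.

\textbf{Normalization:} suppose that $f$ is as in Definition~\ref{D:model} outside an invariant subsurface $S$, which carries no mass and borders on periodic pieces. Then an isotopy supported in $S$ turns $f$ into a model, as follows.

The Nielsen--Thurston theorem~\cite{FLP} cuts $S$ into periodic and pseudo-Anosov parts. Smooth the latter, and regard the disks removed around their interior singularities as periodic pieces. These disks have at least three prongs. Insert a periodic annulus along each reducing curve and each component of $\partial S$. Restore the isotopy class by twist annuli between adjacent periodic pieces, uniting the two pieces when no twist is needed. Finally, thicken each circle of fixed points inside a twist annulus to an identity annulus, and replace each isolated fixed point of a periodic piece by an identity disk attached with $|\tau|\leq1/2$. All the new pieces have mass zero.

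\subsection{Variation of the masses}
An identity piece with non-empty boundary is \emph{extremal} if all its ends are twist ends and their twists have the same sign. We denote this sign by $\eta(R)$. A non-extremal identity piece is \emph{exceptional} if it is a pair of pants with three twist ends, all leading to extremal pieces. In that case $\eta(R)$ is the sign shared by two of the three twists. For all other pieces $\eta=0$.

Define the \emph{rate} of a periodic piece by
\begin{equation}\label{E:rate}
 w_R=k_R-2\chi(R)+\sum\frac{\eta(R)-\eta(R')}{\tau}.
\end{equation}
The sum runs over the invariant twist ends of $R$, with $R'$ the corresponding neighbor and $\tau$ the twist. The first two terms remove mass in proportion to curvature, as in the Ricci flow. The sum is a correction needed for elliptic orbits.

Every fixed point $x$ of a model is either a hyperbolic point in a pseudo-Anosov piece or a point of an identity piece. In both cases it has an invariant tangent line. Let $\rho(\hat x)\in\frac12\ZZ$ be the number of turns which this line makes along the orbit, relative to the capping. Let $\eta(x)$ be the value of $\eta$ on the piece of $x$, and put
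\[
 \iota(\hat x)=-2\rho(\hat x)-\eta(x).
\]
For a hyperbolic point this is the Conley--Zehnder index. On the sphere, adding a generator of $\pi_2$ to the capping changes $\rho$ by $2$.

\begin{lem}\label{L:euler}
In every model $\sum(k_R-2\chi(R))v_R=0$ and $\sum w_Rv_R=0$. Moreover,
\[
 \Delta_w(\hat x,\hat y)=\iota(\hat y)-\iota(\hat x)
\]
for all capped fixed points $\hat x,\hat y$.
\end{lem}
Proof:
We compute in $H_1(Y\setminus(\Gamma_x\cup\Gamma_y);\RR)$. The class of the closed orbit of a point of $R\setminus\{x,y\}$, divided by its period, depends only on $R$. Call it $\Gamma_R$. Then $Z_w=\sum w_R\Gamma_R$.

Define a line field $\xi$ as follows. On pseudo-Anosov pieces it is tangent to the unstable foliation. On twist annuli it is tangent to the circles $r=\mathrm{const}$. Extend it invariantly over the periodic pieces, with isolated singularities different from $x$ and $y$, by pulling back a line field from the quotient orbifold. By the Poincar\'e--Hopf formula, the indices of the singularities in $R$ add up to $\chi(R)-k_R/2$.

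The field $\xi$ is $f$-invariant outside the smoothing collars. In a collar, the flow of $b(r)\sin(2\pi k\theta)$ gives a homotopy from $\xi$ to $f_*\xi$ which is stationary on both sides of the collar. We thus obtain a section of the square of the vertical tangent bundle of $Y$. Its zero cycle is
\[
 E=\sum(2\chi(R)-k_R)\Gamma_R .
\]
This cycle is Poincar\'e dual to a class pulled back from $H^2(\Sigma)$, so its projection to $H_1(\Sigma;\RR)$ vanishes. This is the first relation. Counting the zeros of the section on the cylinder $C$, we get
\[
 E\cdot C=2\rho(\hat x)-2\rho(\hat y).
\]

Consider an invariant twist annulus between $R$ and $R'$, and orient its core $\sigma$ as part of $\partial R$. Then $\Gamma_{R'}-\Gamma_R=\tau\sigma$. Its two terms in \eqref{E:rate} therefore contribute $-(\eta(R)-\eta(R'))\sigma$ to $Z_w$. Pieces with $\eta\neq0$ have only invariant twist ends. Hence
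\[
 Z_w=-E-\partial T,\qquad T=\sum\eta(R)\,R,
\]
where $T$ is a $2$-chain in the fiber and each $R$ is extended up to the cores of its twist annuli. This gives the second relation. Finally $\partial T\cdot C=\eta(x)-\eta(y)$, so
\[
 \Delta_w(\hat x,\hat y)=2\rho(\hat x)-2\rho(\hat y)+\eta(x)-\eta(y)=\iota(\hat y)-\iota(\hat x).
\]
\Qed

\subsection{The selected orbits}
Call a model \emph{admissible} if $f$ becomes part of a Hamiltonian pair $(f,\nu)$ after the following two adjustments. We may choose a finer smoothing, and we may isotope $f$ in small disks inside the pseudo-Anosov pieces, away from the contractible fixed points and without creating new ones. These adjustments do not affect $G(f,m)$, $\Delta_m$ or $\iota$. On $S^2$ every model is admissible, since $H_1(S^2)=0$.

\begin{lem}\label{L:carrier}
Consider an admissible model in which $\Sigma$ is not a single identity piece. Then $G(f,m)=\Delta_m(\hat x,\hat y)$ for some $\hat x,\hat y$ with $\iota(\hat x)=d$ and $\iota(\hat y)=d'$.
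\end{lem}
Proof:
Up to moving points within an identity piece, there are finitely many capped fixed points with a given value of $\iota$. So it suffices to prove the statement for each Hamiltonian pair $(f,\mu_m+\epsilon\nu)$. We show that $s$ is the action of a point with $\iota=d$. The same argument applies to $s'$.

Let $R$ be an identity piece whose points are contractible. Near $R$ the map $f$ is the time-one map of a function $K$ which vanishes on $R$. Use collar coordinates with $r=0$ on $\partial R$ and $r$ increasing away from $R$. At a twist end $K=K(r)$, and $K'$ has the sign of $\tau$. At a prong end $K=b(r)\sin(2\pi k\theta)$, where $b,b',b''>0$ for small $r>0$.

Perturb $K$ to $K+\delta u$. Here $u$ is a Morse function on $R$, equals $\mathrm{const}\pm r$ near each end, and is cut off further out. At a twist end we take the sign of $\tau$. At a prong end we are free to take either sign. For small $\delta>0$ all fixed points are close to $\Fix(f)$. Those near $R$ are critical points of $K+\delta u$, because the Hamiltonian vector field is $C^1$-small there.

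There are no critical points in the twist collars. A critical point in a prong collar has $\cos(2\pi k\theta)=0$, and its Hessian has determinant $-(2\pi k)^2bb''<0$. So the only local extrema are those of $u$ in $R$. A maximum gives orbits of index $1-2\rho$, a minimum gives orbits of index $-1-2\rho$, and a saddle gives orbits of even index. The parity of $\rho$ does not depend on the capping. Hence at most one of the two kinds of extrema can produce the odd index $d$.

By cancellation of critical points, $u$ can be chosen without maxima if some end has the sign $+$, and without minima if some end has the sign $-$. If $R$ is not extremal, each of these two choices is available. We then arrange that $R$ produces no orbit of index $d$. If $R$ is extremal, we avoid maxima when $\eta(R)=1$ and minima when $\eta(R)=-1$. Then every orbit of odd index near $R$ has index $-2\rho-\eta(R)=\iota$.

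Do this for all such pieces. The perturbed Hamiltonian is non-degenerate, and as $\delta\to0$ its orbits of index $d$ converge to capped fixed points with $\iota=d$. The continuity of $s$ completes the proof.
\Qed

\section{Proof of Theorem~\ref{T:main} for the sphere}\label{S:Proof}

The assumption $\Sigma=S^2$ is used in this section only through admissibility. We write the remaining arguments for arbitrary $\Sigma$.

\subsection{Reduced models}
We want to change the masses at the rates $w_R$. For this, pieces of mass zero must have non-negative rates. A \emph{block} is a component of the complement of the pseudo-Anosov pieces. We use three moves, each performed on a whole $f$-orbit of pieces.

\begin{itemize}
\item[(M1)] Let $R$ be a massless invariant periodic annulus with two twist ends, and suppose that $R$ is not extremal. Replace $R$ and its two twist annuli by one annulus with twist $\tau_1+\tau_2$. If this sum is zero, unite the two neighbors. No integer lies strictly between the rotation angles at the two outer ends, so the result is a model.

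\item[(M2)] Let $R$ be a massless periodic disk with a twist end. If $R$ is not invariant, or if its neighbor is an identity piece, extend the periodic map of the neighbor over $R$ and the twist annulus. Otherwise, provided that $|\tau|>1/2$, replace $\tau$ by $\tau-\sign\tau$.

\item[(M3)] Suppose that a massless block is a disk with at most two prongs. Let $S$ be the adjacent pseudo-Anosov piece, and let $S'$ be its union with all the massless disk components of $\Sigma\setminus S$. Apply normalization to the orbit of $S'$. (Two iterates of $S'$ are nested or disjoint, hence by periodicity they are equal or disjoint.)
\end{itemize}

Each move is an isotopy supported away from the disks of positive mass, so it preserves $G$. A model is \emph{reduced} if no move applies.

Moves (M1) and (M2) do not touch the pseudo-Anosov pieces. They decrease, in the lexicographic order, the pair
\begin{equation}\label{E:complexity}
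 \bigl(\#\{\text{periodic pieces}\},\ \#\{\text{invariant twist annuli with }|\tau|>1/2\}\bigr).
\end{equation}
Move (M3) decreases the number of pseudo-Anosov pieces having a massless complementary disk with at most two prongs. Indeed, a complementary disk of a new pseudo-Anosov piece either comes from an interior singularity, or contains a disk component of $\Sigma\setminus S'$ and so has positive mass. Thus every model becomes reduced after finitely many moves.

\begin{lem}\label{L:rates}
In a reduced model, $m_R=0$ implies $w_R\geq0$.
\end{lem}
Proof:
If $R$ is extremal, every term of the sum in \eqref{E:rate} is non-negative. So $w_R\geq0$ unless $R$ is a disk. For a disk, (M2) gives $\eta(R')=0$ and $|\tau|\leq1/2$, so $w_R=-2+1/|\tau|\geq0$. If $R$ is exceptional, its three twists are $\pm1$ and $w_R=2+0+0-2=0$.

In the remaining cases $\eta(R)=0$, and $R$ has no exceptional neighbor. Suppose $e$ of its ends lead to extremal pieces. Then
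\[
 w_R=k_R-2\chi(R)-\sum 1/|\tau|,
\]
where the sum runs over these $e$ ends.

Suppose $R$ is an identity piece of genus $g$ with $l$ ends. Then $w_R=k_R+4g+2l-4-e$, which is non-negative if $g\geq1$ or $l\geq4$. Let $g=0$. If $l=3$, then $e\leq2$, because $R$ is not exceptional. If $l=2$, there is a prong end by (M1), so $k_R\geq1\geq e$. If $l=1$, the end is a prong end because $R$ is not extremal, and $k_R\geq3$ by (M3).

Suppose $R$ has no fixed points and $e=0$. Only a disk could have a negative rate. Such a disk is not invariant, so by (M2) and (M3) it has at least three prongs.

Finally, suppose $R$ has no fixed points and $e>0$. Then $R$ is invariant, and $f|_R$ has order $n\geq2$. Cap off the ends of $R$. The resulting periodic map acts trivially on homology, because $f$ does. Its fixed points are the centers of the invariant caps, and each has index $1$. By the Lefschetz formula, the capped surface is a sphere and the map is a rotation. Thus $R$ has exactly two invariant ends and $q$ orbits of $n$ other ends, and $\chi(R)=-nq$. Each of the $e\leq2$ twists satisfies $|\tau|\geq1/n$. Hence
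\[
 w_R\geq k_R+2nq-ne .
\]
This is non-negative if $q\geq1$. If $q=0$, then (M1) provides a prong end. Its number of prongs is divisible by $n$, and $e=1$.
\Qed

\subsection{The flow}
Start with a weighted braid which has a realization and has integer masses. Regard slightly enlarged disks of $B$ as periodic pieces, normalize their complement, and reduce the resulting model.

Now let the masses evolve by $\dot m=w$. By Lemmas~\ref{L:euler} and~\ref{L:rates}, this gives reduced models until some positive mass reaches zero. At that moment we stop, reduce the model, and continue with the new rates. The process \emph{terminates} if all the masses vanish, or if $\Sigma$ becomes a single identity piece. It does not depend on the selectors.

\underline{Claim 1:} along the flow, $G$ is an affine function of time with slope $d'-d$.

The moves preserve $G$. Between two stops, we may assume that every periodic piece contains a disk of $B$, and we share its mass among its disks in fixed proportions. By Proposition~\ref{P:stab}, $G(f,m(t))$ is continuous in $t$. By Lemmas~\ref{L:carrier} and~\ref{L:euler}, its graph lies in a finite union of lines of slope $d'-d$. So it lies in one of them. Note also that if all the masses tend to zero, then so does $G$, since it is one of finitely many linear functions of $m$.

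\underline{Claim 2:} there are finitely many stops in any bounded time interval.

The terms of the sum in \eqref{E:rate} cancel in pairs within a block $W$. So the mass of $W$ changes at the integer rate $k_W-2\chi(W)$, where $k_W$ counts the prongs along $\partial W$. Moves (M1) and (M2) preserve the blocks and their masses. After (M3), each block is a union of old blocks and massless subsurfaces.

Suppose that at an integer time $n$ the model is reduced and all blocks have integer mass. This holds for $n=0$. Every disk block with at most two prongs then has mass at least $1$ and rate at least $-1$. So (M3) does not apply before time $n+1$.

By Lemma~\ref{L:rates}, each stop requires at least one move. Each stop before time $n+1$ therefore decreases \eqref{E:complexity}, and there are finitely many of them. At time $n+1$ the masses of the blocks are again integers, and they remain so after reduction. The claim follows by induction.

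\underline{Claim 3:} the process terminates.

Apply Claim 1 to $G=c-c^-$. This function is non-negative and decreases with speed $2$, so the process can run only for a finite time. By Claim 2, it terminates.

\subsection{Conclusion}
Let $s$ be a selector of degree $1$, and let $G=s-c$. By Claim 1, $G$ is constant along the flow. If all the masses vanish at the end, this constant is zero.

Otherwise $f$ ends as the identity of $\Sigma$. On the sphere, perturb it by a small multiple of the height function. There is then exactly one capped orbit of index $1$, so $G=0$. In positive genus all actions of the identity are equal, and again $G=0$.

Thus $G$ vanishes on weighted braids with integer masses. The condition $\Rot(f,\mu_m)=0$ is given by rational linear equations in $m$. By homogeneity and continuity, $G$ vanishes for all masses.

Finally, let $H$ generate a map $\phi$ with finitely many fixed points, and apply Lemma~\ref{L:closing}. Consider the two families of Hamiltonian pairs
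\[
 (\psi_u\phi,\ \omega),\quad u\in[0,1],\qquad\text{and}\qquad\bigl(\psi_1\phi,\ (1-u)\mu_m+u\omega\bigr),\quad u\in(0,1].
\]
Along both, the countable set of action differences stays the same, so $G$ is constant. Letting $u\to0$ in the second family, we get
\[
 G(H)=G(\psi_1\phi,B,m)=0 .
\]
Such Hamiltonians are $C^\infty$-dense, hence $s=c$.
\Qed

\begin{rmk}
This classifies the selectors of every degree on $S^2$. The operation $s(H)\mapsto-s(\bar H)$ changes the sign of the degree, and adding the area of the sphere raises it by $4$. So there is exactly one selector in each odd degree. There is none in even degree, since a small rotation has no orbits of even index.
\end{rmk}

\section{Adaptation for general surfaces}\label{S:Surf}

Let $\Sigma$ have positive genus. The invariant area form of a model may now have non-zero rotation vector. Section~\ref{S:Proof} applies without change once we prove the following.

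\begin{prop}\label{P:adm}
Every reduced model is admissible.
\end{prop}

We use a theorem of Fried \cite[Expos\'e 14]{FLP}. For manifolds with boundary see \cite[Theorem A.7]{La} and \cite[Theorem 3.13]{LMT}. Let $M$ be the mapping torus of a pseudo-Anosov map of a compact surface, and suppose that $\alpha\in H^1(M;\RR)$ is non-negative on all closed orbits of the suspension flow. Then $\alpha$ lies in the closed cone over the fibered face, and its Thurston norm is minus its pairing with the Euler class of the flow. If there are no interior singularities, this number is half the sum of the values of $\alpha$ on the boundary orbits traced by the unstable prongs. Since $M$ is hyperbolic, the Thurston norm is non-degenerate~\cite{Th}.

Proof of Proposition~\ref{P:adm}:
Let $\cC\subset H_1(\Sigma;\RR)$ be the convex cone generated by the vectors $v_R$ and by the rotation vectors of the unmarked periodic orbits of the pseudo-Anosov maps. Any finite number of these orbits survive a sufficiently fine smoothing. Let $\alpha\in H^1(\Sigma;\RR)$ be non-negative on $\cC$.

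\underline{Step 1:} $f$ maps every non-separating circle of the decomposition to itself.

Otherwise the circle and its image, which are isotopic as oriented curves, bound an annulus. The iterates of this annulus close up and cover $\Sigma$. Then $\Sigma$ is a torus, and all orbits cross the circle with the same non-zero mean speed. This contradicts $\sum m_Rv_R=0$.

\underline{Step 2:} $\alpha(v_R)=0$ for all periodic pieces.

For pieces of positive mass this follows from $\sum m_Rv_R=0$. For the others we use the relation
\begin{equation}\label{E:relation}
 \sum(k_R-2\chi(R))\,\alpha(v_R)=0
\end{equation}
from Lemma~\ref{L:euler}.

By (M2), a massless disk with a twist end is attached along an invariant end to a piece without fixed points. The two have the same rotation vector. For this step only, regard the disk and its twist annulus as part of that piece. Relation \eqref{E:relation} remains valid. Recall from the proof of Lemma~\ref{L:rates} that a piece without fixed points has at most two invariant ends.

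Now no massless piece is a disk with a twist end, since it would come from an annulus to which (M1) applies. By (M3), none is a disk with at most two prongs. So the coefficient of a massless piece in \eqref{E:relation} is positive, except for annuli with two twist ends, where it is zero. Since all $\alpha(v_R)\geq0$, we get $\alpha(v_R)=0$ for all pieces except possibly these annuli.

Let $R$ be such an annulus. If its core is separating, then $v_R$ equals the rotation vector of each neighbor. Otherwise $f$ preserves both ends of $R$, by Step 1. Then $R$ has absorbed no disk, and it is extremal by (M1). Its two twists have the same sign, so $v_R$ lies strictly between the rotation vectors of its neighbors. In both cases $\alpha(v_R)$ is an average, with positive weights, of the values at the two neighbors. The maximum principle gives $\alpha(v_R)=0$.

\underline{Step 3:} $\alpha$ vanishes on the rotation vector of every invariant measure, for any smoothing.

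On periodic pieces this is Step 2. In a twist annulus, all rotation vectors lie between those of the two ends. Let $M\subset Y$ be the mapping torus of an orbit of pseudo-Anosov pieces. The pullback of $\alpha$ to $M$ is non-negative on the closed orbits, and it vanishes on the boundary orbits by Step 2. By Fried's theorem its Thurston norm is zero. So it is zero in $H^1(M;\RR)$, which completes this step.

\underline{Step 4:} construction of the Hamiltonian pair.

We have shown that every linear functional which is non-negative on $\cC$ vanishes on $\cC$ and on $\Rot(f,\nu)$, for every invariant area form $\nu$. Therefore the closure of $\cC$ is a linear subspace containing $\Rot(f,\nu)$. Since $\cC$ is convex, it equals this subspace. In particular, finitely many of its non-zero generators already generate it as a cone.

Choose the smoothing so that the corresponding pseudo-Anosov orbits survive. Near one point of each such orbit, compose $f$ with a Hamiltonian diffeomorphism of a small disk, so that the first return map becomes the identity near the orbit. These orbits have non-zero rotation vectors, so none of them is a contractible fixed point. Thus no contractible fixed points are created, and $\Rot(f,\nu)$ is unchanged.

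Each of the chosen generators is now the rotation vector of a cycle of disks. Adding to $\nu$ suitable non-negative invariant forms supported in these disks, we obtain an invariant area form with zero rotation vector.
\Qed

This completes the proof of Theorem~\ref{T:main}.

\begin{rmk}
The flow also computes the spectral norm. In positive genus $c-c^-$ vanishes at termination. By Claim 1, its value on a weighted braid with integer masses is exactly twice the time which the flow takes to unwind the braid.
\end{rmk}

\end{document}
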